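\documentclass[11pt,onecolumn]{article}
\usepackage{amsmath,amssymb,geometry,caption,algorithm,algpseudocode}
\newenvironment{proof}{{\em Proof.} }{\hfill$\Box$\vspace{0.1in}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]

\begin{document}
\title{Improved Upper Bounds for Online Parallel Machine Scheduling:\\ Ratio $1.91$ for Every Number of Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that online makespan minimization on $m$ identical machines admits a deterministic polynomial-time $1.91$-competitive algorithm for every $m$. The best bound in the literature is $1.9201$, and analyses based on the three classical estimates of the optimum cannot get below $1.917$. For each $m\ge7$ we also give an algorithm whose ratio $\rho_m$ solves an explicit equation; for example, $\rho_7<1.8159$, $\rho_{10}<1.8479$ and $\rho_{20}<1.8848$. For $7\le m\le50$, this is exactly the best ratio obtainable from the classical estimates. The proofs use no computer search.
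\vskip 2mm\noindent\textbf{Keywords:} Online scheduling, Makespan, Identical machines, Competitive analysis.
\end{abstract}

\section{Introduction}

In online parallel machine scheduling, jobs are presented one at a time. Each must be placed, at once and permanently, on one of $m$ identical machines. The processing time of a job, which we also call its \emph{size}, becomes known when the job is presented. The \emph{load} of a machine is the total size of its jobs, and the \emph{makespan} is the largest load. A deterministic online algorithm is \emph{$c$-competitive} if its makespan never exceeds $c\,C^*$, where $C^*$ is the optimal offline makespan of the jobs presented.

The smallest attainable $c$ is known only for $m\le3$. Xiao and Tan \cite{XT26} recently raised the lower bound for arbitrary $m$ to $1.887111$, and improved the lower bounds for many fixed $m\ge5$. This paper narrows the same gaps from above.

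An upper bound is proved by comparing the makespan with quantities that cannot exceed $C^*$. The established analyses use three \emph{classical estimates}: the average load, the largest size, and twice the $(m+1)$-th largest size. They lead to the ratio $1.9201$ of Fleischer and Wahl \cite{FW00}. Albers \cite{Albers02} showed that for large $m$ they cannot give a ratio below $1.917$.

Our main result is the ratio $1.91$ for all $m$ (Theorem~\ref{main}). The critical situation for earlier algorithms is a nearly flat schedule, followed by $m$ jobs of size at least $C^*/2$ and one job of size $C^*$. We show that our algorithm can be driven into a nearly flat schedule only by $m$ further large jobs. These obstruct the offline packing, which yields a fourth estimate of the optimum. The main difficulty is that sizes need not increase: a very large job dropped on a lightly loaded machine can erase the imbalance that the algorithm has built up. We prevent this by letting such jobs skip the lightest seventh of the machines.

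For moderate $m$, a simpler algorithm does better. Its ratio is the number $\rho_m$ defined in \eqref{rho}, which is at most $1.91$ for $m\le69$ (Theorem~\ref{fixed}). For $7\le m\le50$, no analysis based on the classical estimates can improve on it (Theorem~\ref{tight}). Table~\ref{tab} lists some values. For arbitrary $m$ the gap shrinks from $0.033$ to $0.023$, and for $m=20$ from $0.064$ to $0.026$. We do not close these gaps.

\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
$m$ & 7 & 8 & 10 & 12 & 20 & 24 & 50 & arbitrary\\ \hline
Lower bound \cite{XT26} & 1.7931 & 1.8047 & 1.8224 & 1.8350 & 1.8592 & 1.8636 & 1.8748 & 1.8871\\
Upper bound \cite{CVW94,Albers99,FW00} & 1.8229 & 1.8413 & 1.8687 & 1.8881 & 1.923 & 1.923 & 1.923 & 1.9201\\
This paper & 1.8159 & 1.8293 & 1.8479 & 1.8607 & 1.8848 & 1.8905 & 1.9060 & 1.91\\ \hline
\end{tabular}
\caption{Comparison of bounds.}\label{tab}
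\end{table}

\textbf{Related Work:} Graham's List Scheduling \cite{Graham66} is $(2-1/m)$-competitive, which is optimal for $m\le3$ \cite{FKT89}. Better algorithms for fixed $m$ were given by Galambos and Woeginger \cite{GW93} and by Chen, van Vliet and Woeginger \cite{CVW94}. For arbitrary $m$, the ratio fell to $1.986$ \cite{BFKV95}, $1.945$ \cite{KPT96} and $1.923$ \cite{Albers99}, and then to $1+\sqrt{(1+\ln2)/2}<1.9201$ as $m\to\infty$ \cite{FW00}. Approximation schemes for the optimal ratio exist for each fixed $m$ \cite{MW13}, but they do not supply numerical bounds.

Two of our ingredients come from this work. One is to keep the schedule unbalanced by placing jobs on heavier machines. The other is the geometric growth of jobs that cannot be so placed, which we use as in \cite{Albers99,FW00}. The algorithm of Section 3 is a modification of that of \cite{FW00}, analysed exactly for finite $m$.

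The lower bounds of Rudin \cite{Rudin01} and of Xiao and Tan \cite{XT26} present jobs in phases of $m$. The way consecutive phases interfere in the offline packing of those instances suggested our fourth estimate. Janke \cite{Janke26} showed for $m=4$ that adaptive adversaries with non-monotone sizes give stronger bounds than the known phase constructions.

Section 2 treats $m\ge70$, and Section 3 gives the bounds for fixed $m$. Section 4 concludes, and the appendix proves a lemma on the parameters of Section 3.

\section{Arbitrary Number of Machines}

Throughout this section,
\[
m\ge70,\qquad c=1.91,\qquad \gamma=c-1=0.91,\qquad k=\lfloor m/7\rfloor .
\]
We first describe the algorithm. We then assume that it fails and show that, shortly before the failure, the schedule was nearly flat. Finally we show that this is impossible.

\subsection{General Framework}

When a job arrives, we \emph{rank} the machines by load, $\ell_1\le\dots\le\ell_m$, breaking ties by index. The average load is $V$. A job \emph{crosses} the level $y>0$ if it raises the load of its machine from less than $y$ to at least $y$. The \emph{overshoot} at level $y$ of a machine with load $\ell$ is $\max\{\ell-y,0\}$, and $\Omega(y)$ is the average overshoot of all machines.

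Let $q_1\ge q_2\ge\cdots$ be the sizes presented so far, including the current job and padded with zeros. With $h=\lfloor m/2\rfloor+1$, put
\[
\Lambda=\max\Big\{\frac1m\sum_i q_i,\ \ q_1,\ \ \min\{q_h+q_{h+m},\,3q_{h+m}\}\Big\}.
\]

\begin{lemma}
$\Lambda\le C^*$.
\end{lemma}
\begin{proof}
Only the third term needs an argument. If $C^*<q_h+q_{h+m}$, then in an optimal schedule none of the $h$ largest jobs shares a machine with another of the $h+m$ largest. The other $m$ of these jobs lie on $m-h<m/2$ machines, so some machine holds three of them.
\end{proof}

Let $M$ be a machine with load less than $y$. The level $y$ is \emph{protected for $M$} if one of the following holds.
\begin{itemize}
\item[(P1)] For some $\mu\in[\frac17,\frac13]$, at least $\lfloor\mu m\rfloor$ machines other than $M$ have loads in $[(1-\frac32\mu)y,\,y)$.
\item[(P2)] At least $k$ machines other than $M$ have loads in $[y/2,\,y)$, and $\Omega(y)\ge0.05y$.
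\item[(P3)] At least $m/4$ machines have load at least $1.4y$.
\end{itemize}
The machines counted in (P1) and (P2) are \emph{witnesses}. In both cases there are at least $k$ of them, each with load at least $y/2$.

A machine with load $\ell$ is \emph{admissible} for a job of size $p$ if $\ell+p\le c\Lambda$ and every level in $(\ell,\ell+p]$ is protected for it. The protected levels form polynomially many intervals, so admissibility can be tested in polynomial time.

\subsection{Procedure \texttt{Assign}}

\begin{algorithm}[H]
\caption*{\textbf{Procedure $\texttt{Assign}(p)$}}
\begin{algorithmic}[1]
\If{some machine is admissible}
\State use an admissible machine of largest load and \Return \Comment{stack move}
\EndIf
\If{$\ell_1<0.82p$}
\State let $i\le k+1$ be the largest rank with $\ell_i<0.82p$, and set $z\gets\ell_i$
\If{(S1) $\ell_1+p\ge1.95z$, \ (S2) $\ell_1+p\ge1.4\ell_{2k+1}$ \ and \ (S3) $\ell_1\ge0.09(z+p)$}
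\State use the machine of rank $i$ and \Return \Comment{skip move}
\EndIf
\EndIf
\State use the machine of rank $1$ \Comment{greedy move}
\end{algorithmic}
\end{algorithm}

Suppose that \texttt{Assign} is not $c$-competitive, and stop the instance at the first job after which the makespan exceeds $cC^*$. A stack move produces a load of at most $c\Lambda$, and a skip move a load below $1.82p$. So the last job, of size $p$, is placed by a greedy move, and $\ell_1+p>cC^*$. Put
\[
L=2\gamma=1.82,\qquad S=L-1=0.82,
\]
and scale the instance so that $\ell_1=L$ when the last job arrives. Since $p\le C^*$, we have $C^*<L/\gamma=2$. The earlier jobs have total size at most $mC^*-p<(m-c)C^*+L<2m-2$. Hence at all times before the last job,
\begin{equation}\label{vol}
V<2-2/m\qquad\text{and}\qquad \Omega(L)<0.18 .
\end{equation}
The second bound holds because overshoots never decrease and all machines eventually reach $L$. From now on we consider only these times.

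A machine is \emph{open} while its load is less than $L$, and \emph{closed} afterwards. The number of open machines is $n$; when we speak of a job, $n$ and the loads refer to the moment of its arrival. A \emph{closing job} is one that crosses $L$. It is \emph{cheap} if its size is at most $1$.

The last job has size greater than $cC^*-L\ge\gamma L>1$. As $C^*<2$, at most $m$ jobs are larger than $1$. Therefore \emph{some closing job is cheap}.

\subsection{Growth of the Closing Jobs}

When $n\le0.48m$, let $T$ be the $(k+1)$-th smallest load of a closed machine.

\begin{lemma}\label{force}
A closing job that arrives when $n\le0.48m$ has size $p>\min\{c\Lambda,2L\}-T$. If $n\le0.37m$, then also $p>\min\{c\Lambda-T,\,L\}$.
\end{lemma}
\begin{proof}
Let $M$ be the $(k+1)$-th closed machine by rank. We show that all levels in $(T,2L]$ are protected for $M$, and all levels in $(T,2T]$ if $n\le0.37m$. Then $M$ is admissible for any job violating the claim, and such a job would go to a closed machine.

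Let $T<y\le2L$ and $g=1-L/y\le\frac12$. If $g\le\frac3{14}$, the $k$ closed machines ranked below $M$ give (P1) with $\mu=\frac17$. Otherwise, by \eqref{vol}, fewer than $\frac9{91}\frac{1-g}{g}m$ machines have load at least $y$. So more than $(0.52-\frac9{91}\frac{1-g}g)m-1$ machines other than $M$ have loads in $[L,y)$. The function $0.52-\frac9{91}\frac{1-g}g-\frac23g$ is concave, and it exceeds $\frac1{70}$ at $g=\frac3{14}$ and at $g=\frac12$. Thus (P1) holds with $\mu=\frac23g$.

If $2L<y\le2T$ and $n\le0.37m$, at least $0.63m-k-1-\frac9{91}m>m/3$ machines other than $M$ have loads in $[T,y)$. This gives (P1) with $\mu=\frac13$.
\end{proof}

Fix a set $F$ of at most $0.48m$ machines, and put
\[
\nu=\frac{m-|F|-k}{m}>0.3771,\qquad \theta=\max\{0,1-c\nu\}<0.28 .
\]
Let $\delta$ be the largest value of $T-L$ seen by a closing job that arrives when all machines outside $F$ are closed. Let $V_F$ be the average load after every load outside $F$ is replaced by $L$, and define
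\[
Y=cV_F-L-\theta\delta .
\]
The quantity $Y$ never decreases. Once all machines outside $F$ are closed, at least $\nu m$ of them have load at least $T$. Hence, for a closing job of size $p$ arriving at such a time with $n\le0.37m$, Lemma~\ref{force} gives
\begin{equation}\label{step}
p>\min\{Y^+,L\},
\end{equation}
where $Y^+=Y+cp/m$ is the value of $Y$ after the job.

\begin{lemma}\label{grow}
Consider a time at which $n\le0.37m$ and all open machines lie in $F$. Let $\omega m$ be the total overshoot at level $L$ outside $F$. Let $r\in\{0,1\}$ be a lower bound on the sizes of all later closing jobs, and assume $Y>0$ if $r=0$. Define $\psi$ by $\psi(L)=0$ and $\psi'(t)=1/\min\{\max\{t,r\},L\}$. Then
\[
\psi(Y)+\frac{cn}m<\frac9{91}-\frac{\max\{\delta,c\omega\}}L-\frac{2c}{Lm}.
\]
\end{lemma}
\begin{proof}
By \eqref{step}, and since $\psi'$ is nonincreasing, each of the $n$ later closing jobs increases $\psi(Y)$ by at least $(cp/m)\,\psi'(Y^+)\ge c/m$.

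Let $Y_f$ and $\omega_f$ be the final values. We have $\omega_f\ge\max\{\omega,\nu\delta\}$, and $Y_f+\theta\delta+c\omega_f=cV-L<2-2c/m$ by \eqref{vol}. Hence $Y_f<2-2c/m-\max\{\delta,c\omega\}$. The claim follows from $\psi(t)\le t/L-1$ and $2/L-1=9/91$.
\end{proof}

\begin{lemma}\label{nostack}
No stack move closes a machine.
\end{lemma}
\begin{proof}
Consider the last stack move that does. Then $L$ was protected. Condition (P3) would give $\Omega(L)\ge0.182$, contradicting \eqref{vol}. So there were $w=\lfloor\mu m\rfloor$ witnesses with loads in $[(1-g)L,L)$, where $g=\frac32\mu$ under (P1), and $(\mu,g)=(\frac17,\frac12)$ under (P2).

Consider the first time after this move at which $n=w$. Suppose that $j$ of the open machines then have load less than $(1-g)L$. At least $j$ witnesses are closed. Each was closed while those $j$ machines were lighter, hence by a skip move, and so $j\le k$.

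Pair the $j$ light machines with $j$ closed witnesses. A witness closed from load $z\ge(1-g)L\ge L/2$ has overshoot at least $2.95z-\ell_1-L$ by (S1), where $\ell_1$ is at most the present load of its partner. So the overshoot of the witness and the load of its partner sum to at least $z-0.025L$.

Let $F$ consist of the open machines and the $j$ paired witnesses, so that $|F|\le m/3+m/7<0.48m$. Then
\[
cV_F-L\ \ge\ X:=L\,(\gamma-c\mu g-0.025c/7)>1.06 .
\]
Since $\nu\delta<0.18$, we have $X-\theta\delta>0.92$. Therefore
\[
\psi(Y)\ge\ln\frac{X-\theta\delta}{L}\ge\ln\frac XL-\frac{\theta\delta}{0.92}\ge\ln\frac XL-\frac\delta L
\]
for $r=0$. Also $cw/m>c\mu-2c/(Lm)$.

Under (P1), Lemma~\ref{grow} now gives
\[
c\mu+\ln\big(\gamma-\tfrac32c\mu^2-0.025c/7\big)<\tfrac9{91}<0.099 .
\]
The left side is concave in $\mu$. It exceeds $0.104$ at $\mu=\frac17$ and $0.100$ at $\mu=\frac13$, a contradiction.

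Under (P2), we have $|F|\le2k$, so $\theta=0$, and $\omega\ge0.05L$. The lemma gives
\[
c/7+\ln(\gamma-c/14-0.025c/7)+0.05c<\tfrac9{91}.
\]
The left side exceeds $0.102$, again a contradiction.
\end{proof}

Thus every closing job goes to a machine of rank at most $k+1$. A closing job placed by a skip move is larger than $1$, because $L\le z+p<1.82p$. So a cheap closing job is placed by a greedy move, and it arrives when $\ell_1\ge S$.

\subsection{A Nearly Flat Schedule}

Define
\[
\beta=\frac{\ln L+9/91}{c}=0.365307\ldots,\qquad
\sigma=\beta-\frac{\gamma L-1}{c}=0.021747\ldots,\qquad n_1=\lfloor\beta m\rfloor .
\]
Let $\tau$ be the later of two moments: the one just after the last cheap closing job, and the one at which $n$ drops to $n_1$. At time $\tau$, let $n^*$ be the number of open machines, and let $a=S+\varphi$ be the smallest load. Then $\varphi\ge0$. Put
\[
W=\frac1m\sum_{\text{open at }\tau}(\ell-a),\qquad E=\frac1m\sum_{\text{open at }\tau}(\ell-S)=\frac{n^*}m\varphi+W .
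\]
We say that $\xi\in(0,0.3]$ is a \emph{surplus} if both of the following hold.
\begin{itemize}
\item[(i)] If the first cheap closing job arrives when $n\le0.48m$, then $c\Lambda\ge L+1+\xi$ for that job.
\item[(ii)] Every later closing job that arrives when $n_1<n\le0.48m$ has $c\Lambda\ge L+(L-\ell_1)+\xi$.
\end{itemize}

\begin{lemma}\label{master}
We have $n^*>0.338m$ and $E<\sigma-1/m$. If $\xi$ is zero or a surplus, then
\begin{equation}\label{key}
\beta\varphi+W+0.107\,\xi+0.7/m<\sigma .
\end{equation}
\end{lemma}
\begin{proof}
Let $F$ be the last $\lfloor0.48m\rfloor$ machines to close, and let $Om$ be the total overshoot at level $L$ within $F$ at time $\tau$. At that time,
\[
Y=\gamma L-cn^*/m+c(E+O)-\theta\delta .
\]
All later closing jobs are larger than $1$, so Lemma~\ref{grow} applies with $r=1$.

We claim that $Y\le1$. If $n^*<n_1$, this is \eqref{step} for the last cheap closing job. If $n^*=n_1$ and $Y>1$, then $\psi(Y)>-\ln L$, and the lemma gives $n_1<\beta m-2/L$, which is false. So $\psi(Y)=Y-1-\ln L$. As $(1/L-\theta)/c>0.141$, the lemma yields
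\begin{equation}\label{EO}
E+O+0.141\,\delta<\sigma-1.09/m .
\end{equation}
In particular, $E<\sigma-1/m$ and $\delta<0.155$.

Suppose that $n^*<n_1$. When the last cheap closing job arrived, at least $m-n_1-k>0.4918m$ machines had load at least $T$. Lemma~\ref{force} therefore gives $1>\gamma L-cn^*/m+cE-0.061\delta$, and so
\begin{equation}\label{nstar}
n^*/m>\beta-\sigma+E-0.032\,\delta .
\end{equation}
Hence $n^*>0.338m$, which also holds when $n^*=n_1$. It follows that $\varphi<0.065$.

If $n^*=n_1$, then $E\ge(\beta-1/m)\varphi+W$. Otherwise \eqref{nstar} gives $(1-\varphi)E\ge(\beta-\sigma-0.032\delta)\varphi+W$. Combining either bound with \eqref{EO}, we obtain
\begin{equation}\label{pre}
\beta\varphi+W+0.935\,(O+0.12\,\delta)+1/m<\sigma .
\end{equation}
This proves \eqref{key} for $\xi=0$.

Now let $\xi$ be a surplus. If the first cheap closing job arrives when $n\le0.48m$, then Lemma~\ref{force} and (i) give $\delta\ge\xi$. Otherwise, consider the closing jobs that arrive when $n_1<n\le0.48m$. There are at least $0.1146m-1$ of them, and they close machines of $F$ by time $\tau$. By Lemma~\ref{force} and (ii), each has size greater than $L-\ell_1+\xi-\delta$, so it creates overshoot at least $\xi-\delta$. In both cases $O+0.12\delta\ge(0.1146-1/m)\xi$, and \eqref{key} follows from \eqref{pre}.
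\end{proof}

The next lemma transfers this flatness to all earlier times.

\begin{lemma}\label{persist}
\begin{itemize}
\item[(a)] If $j\le n^*-k$ distinct machines have loads $y_1,\dots,y_j<L$, each at some time up to $\tau$, then $mW\ge\sum_i(y_i-a)$.
\item[(b)] For $0.933\le y<L$, at any time up to $\tau$, fewer than $(\sigma m-1)/(y-S)$ machines have loads in $[y,L)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $N(y)$ be the number of machines whose load lies in $[y,L)$ at some time up to $\tau$. Such a machine leaves the interval only by being closed. It then has rank at most $k+1$ while $n>n^*$, so at least $n^*-k$ machines remain in the interval. Hence at time $\tau$ at least $\min\{N(y),n^*-k\}$ loads lie in $[y,L)$.

Integrating over $y\in(a,L)$ gives (a). Also $\min\{N(y),n^*-k\}(y-S)\le mE<\sigma m-1$. Since $n^*-k>0.195m$ and $0.195\cdot0.113>\sigma$, this gives (b).
\end{proof}

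\subsection{Low Machines}

By \eqref{key}, $\varphi<0.0596$. Put
\[
x=\varphi/0.82<0.0727,\qquad y_0=S-x>0.747,
\]
so that $a=0.82(1+x)$ and $a-y_0=1.82x$. A machine is \emph{low} while its load is less than $y_0$. Low machines can exist only before the first cheap closing job, and hence only before $\tau$.

\begin{lemma}\label{skip}
A closing job that arrives while some machine is low is placed by a skip move. From then on, all loads are at least $0.1638$.
\end{lemma}
\begin{proof}
Suppose the move is greedy. Then $\ell_1+p\ge L$ and $\ell_1<S$, so $\ell_1<0.82p$. Hence one of (S1), (S2), (S3) fails.

If (S1) fails, then $z>L/1.95>0.933$, and $n-k>0.195m$ machines have loads in $[0.933,L)$. If (S2) fails, then $n-2k>0.052m$ machines have loads in $[1.3,L)$. Both contradict Lemma~\ref{persist}(b).

If (S1) holds and (S3) fails, then $\ell_1<0.09\big((\ell_1+p)/1.95+p\big)$. Thus $\ell_1<0.143p$ and $p>1.59$. From this job on, $c\Lambda>L+1+0.21$, so $0.21$ is a surplus. This contradicts \eqref{key}.

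So the move is a skip move, and (S3) gives $\ell_1\ge0.09L=0.1638$.
\end{proof}

\begin{lemma}\label{low}
Suppose that a job of size $p$ is placed on a low machine while at most $k$ machines are low. Let $T_0$ be the $(k+1)$-th smallest load among the machines that are not low.
\begin{itemize}
\item[(a)] If no machine is closed, then $p>\min\{c\Lambda-T_0,\,y_0\}$.
\item[(b)] If some machine is closed, then $p>y_0$.
\item[(c)] The job is not a closing job.
\end{itemize}
\end{lemma}
\begin{proof}
No machine with load at least $y_0$ is admissible for the job. If some machine is closed, then $\Lambda>1$, because no cheap closing job has arrived yet. By Lemma~\ref{persist}(b), fewer than $0.168m$ loads lie in $[0.95,L)$, and fewer than $0.0454m-2$ lie in $[1.3,L)$.

\emph{Fewer than $m/4$ machines are closed.} More than $0.46m$ loads lie in $[T_0,L)$, so $T_0<0.95$. We show that every level $y\in(T_0,2T_0]$ is protected for the machine that defines $T_0$.
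\begin{itemize}
\item If $y\le\frac{14}{11}y_0$, then (P1) holds with $\mu=\frac17$.
\item If $\frac{14}{11}y_0<y\le2y_0$, then $y>0.95$. At least $0.75m-k-0.168m-1>m/3$ other loads lie in $[y_0,y)$, so (P1) holds with $\mu=\frac13$.
\item If $y>2y_0$, then at least $0.75m-2k-0.0454m>m/3$ other loads lie in $[T_0,y)$, so (P1) again holds with $\mu=\frac13$.
\end{itemize}
Hence $p>\min\{c\Lambda-T_0,y_0\}$. This proves (a). If some machine is closed, then $c\Lambda-T_0>0.96$, and so $p>y_0$.

\emph{At least $m/4$ machines are closed.} Let $z_0$ be the smallest load of a machine that is not low. At least $n^*-k>0.195m$ loads lie in $[z_0,L)$. By Lemma~\ref{persist}(a) and \eqref{key},
\begin{equation}\label{z0}
z_0<a+(\sigma-\beta\varphi)/0.195<0.932-0.87\varphi .
\end{equation}
We show that every level $y$ with $z_0<y\le\min\{2z_0,1.64\}$ is protected for a machine of load $z_0$. If $y\le1.3$, then (P3) holds. If $y>1.3$, at least $n-k-0.0454m$ other loads lie in $[z_0,y)$, and there are two cases.
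\begin{itemize}
\item If $n\ge0.54m$, this number exceeds $m/3$, and (P1) holds.
\item If $n<0.54m$, the number still exceeds $0.149m>k$. Also $\Omega(y)\ge0.46(L-1.64)>0.05y$, so (P2) holds.
\end{itemize}
Since $c\Lambda>1.64$, we conclude that
\begin{equation}\label{weak}
p>\min\{y_0,\,1.64-z_0\}.
\end{equation}

Whenever some machine is closed, we thus have $p>\min\{y_0,\,0.708+0.87\varphi\}>a-0.1638$. By Lemma~\ref{skip}, the job then raises its machine above $a$.

Let $M^*$ be a machine with load $a$ at time $\tau$. Consider any time at which at most $k$ machines are low, and either some machine is closed or a closing job is arriving. If $M^*$ were low at such a time, its next job would raise it above $a$, which is impossible. So at any such time $M^*$ is not low, and the smallest load $z_0$ of a machine that is not low is at most $a$. Then $1.64-z_0\ge0.82-\varphi\ge y_0$, and \eqref{weak} completes the proof of (b).

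For (c), a job that closes a low machine has $p>L-y_0=1+x$. So $0.82p>a\ge z_0$, and $z_0$ is among $\ell_1,\dots,\ell_{k+1}$. By Lemma~\ref{skip} the move is a skip move. It therefore selects a load $z\ge z_0$, a contradiction.
\end{proof}

\subsection{The Competitive Ratio}

\begin{theorem}\label{large}
For every $m\ge70$, Procedure \texttt{Assign} is $1.91$-competitive.
\end{theorem}
\begin{proof}
We continue with the supposed counterexample and contradict \eqref{key}. Note that $\beta\varphi\ge0.299552x$.

\emph{Case 1: more than $k$ machines are low when the first closing job arrives.} Consider the last $k$ machines to remain low. By Lemmas~\ref{skip} and~\ref{low}, each of them later has a load in $(0.1638+y_0,\,L)$. Lemma~\ref{persist}(a) gives
\[
W\ge\frac km(0.1638-1.82x)\ge0.0234-0.26x-0.17/m ,
\]
which contradicts \eqref{key} with $\xi=0$.

\emph{Case 2: at most $k$ machines are low when the first closing job arrives.} By Lemma~\ref{low}(c), the $m$ jobs that cross $y_0$ are distinct from the closing jobs. Let $b_0$ be the smallest of their sizes, and put
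\[
b^*=\frac{\gamma y_0}{1+3c/28}\in(0.56,0.62),\qquad b=\min\{\max\{b_0,0.505\},\,b^*\},\qquad \xi=c\,(b-0.505).
\]

\emph{Step 1: $\xi$ is zero or a surplus.} Suppose $\xi>0$, so that $b_0\ge b>\frac12$. Consider a job covered by (i) or (ii) in the definition of a surplus. Put $v=1$ in the first case and $v=L-\ell_1$ in the second; then $1-\varphi\le v\le1$.

Every earlier closing job has size at least $v$, and there are at least $0.52m\ge h$ of them. All $m$ jobs crossing $y_0$ have also arrived. Hence $q_h\ge v$ and $q_{h+m}\ge b$, so $\Lambda\ge\min\{v+b,3b\}=v+b$. Therefore
\[
c\Lambda-L-v\ge\gamma(1-\varphi)+cb-L=\xi+0.05455-0.91\varphi\ge\xi ,
\]
as required.

If $b=b^*$, then $0.107\xi\ge0.0233-0.156x$, which already contradicts \eqref{key}. So we may assume that $b_0\le b<b^*$.

\emph{Step 2: many machines cross $y_0$ from nearby.} Call a machine \emph{near} if it crosses $y_0$ from a load of at least $y_0-b$. Let $l=\lfloor3m/28\rfloor\le k$. While no machine is closed, (P3) cannot hold at level $y_0$, by Lemma~\ref{persist}(b). So a stack move that crosses $y_0$ at such a time has $k$ witnesses. They are all near, since $b>y_0/2$.

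We claim that at least $l$ machines are near. Consider a job of size $b_0$ that crosses $y_0$. By Lemma~\ref{low}(b), no machine is closed when it arrives. Let $n_0$ be the number of low machines at that time.
\begin{itemize}
\item If the move is a stack move, its witnesses prove the claim.
\item If it is a skip move and $n_0>2k$, the machines of ranks $k+2,\dots,2k+1$ are near.
\item Otherwise the move is greedy or (S2) applies with $\ell_{2k+1}\ge y_0$. Either way $\ell_1+b_0\ge y_0$, so all $n_0$ low machines are near.
\end{itemize}
In the last case, suppose $n_0<l$. At least $m-2k>m/c$ machines have load at least $T_0$, so $c\Lambda-T_0\ge\gamma y_0-cn_0b_0/m$. Lemma~\ref{low}(a) then gives $b_0>b^*$, which is false. This proves the claim.

\emph{Step 3: the last near machines end up well above $y_0$.} Let $R_1,\dots,R_l$ be the last $l$ near machines to cross $y_0$, in this order. Define
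\[
X_0=\gamma y_0-cbl/m,\qquad X_i=X_0(1-c/m)^{-i}.
\]
As $m\ge70$, we have $X_l\le1.24(0.91y_0-0.089)\le y_0$. We show by induction that the job with which $R_i$ crosses $y_0$ brings its load to at least $y_0-b+X_i$. Let $p$ be the size of this job.

If some machine is closed, then $p>y_0\ge X_i$ by Lemma~\ref{low}(b). So assume that none is. The move is not a stack move, since its $k\ge l$ witnesses would be near machines that cross $y_0$ later.

If it is a skip move, then at most $k$ machines are ranked below $R_i$, and the low machines ranked above it are among $R_{i+1},\dots,R_l$. Hence $\ell_{2k+1}\ge y_0$. By (S2), the new load is at least $1.4y_0\ge2y_0-b\ge y_0-b+X_i$.

If it is a greedy move, the low machines are exactly $R_i,\dots,R_l$, each with load at least $y_0-b$. At least $m-2k>m/c$ machines outside $\{R_1,\dots,R_l\}$ have load at least $T_0$. By the induction hypothesis,
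\[
c\Lambda-T_0\ \ge\ \gamma y_0-\frac{cbl}m+\frac cm\sum_{j<i}X_j+\frac{cp}m\ =\ X_{i-1}+\frac{cp}m .
\]
Lemma~\ref{low}(a) now gives $p\ge X_i$, which completes the induction.

\emph{Step 4: conclusion.} None of these $l$ jobs is a closing job. By Lemma~\ref{persist}(a),
\[
W\ge\frac1m\sum_{i=1}^l(X_i-b-1.82x)\ge w(l/m),\quad\text{where}\quad
w(t)=(\gamma y_0-cbt)\frac{e^{ct}-1}{c}-t(b+1.82x).
\]
On $[0,\frac3{28}]$ we have $w'(t)=(\gamma y_0-cbt-b)e^{ct}-1.82x<0.3$. Hence
\[
W+0.3/m\ \ge\ w(3/28)\ \ge\ 0.088718-0.131474\,b-0.303194\,x .
\]
Since $0.107\xi=0.20437(b-0.505)$ and $b\ge0.505$, the left side of \eqref{key} is at least
\[
0.088718-0.131474\cdot0.505-0.003642\,x>0.022>\sigma .
\]
This contradiction proves the theorem.
\end{proof}

\section{Upper Bound for a Fixed Number of Machines}

In this section $m\ge7$, and the makespan is compared with the classical estimates
\[
\Lambda_0=\max\Big\{\frac1m\sum_iq_i,\ q_1,\ 2q_{m+1}\Big\}\le C^* .
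\]
For $c\in[\frac32,2]$, write $\gamma=c-1$, $u=c/m$ and $f(i)=(2\gamma^2-iu)(1-u)^{-i}$. Define
\begin{equation}\label{rho}
\rho_m=\min\Big\{c\in[\tfrac32,2]:\ \max_{i\in\{0,1,2,\dots\}}f(i)\ge2(1-u)\Big\}.
\end{equation}
For $m=2,\dots,6$, the same formula gives the known ratios $\frac32,\frac53,\frac{26}{15},\frac{85}{48},\frac95$ of \cite{Graham66,CVW94}.

From now on $c=\rho_m$, $L=2\gamma$ and $S=L-1$. Let $j$ be the largest integer with $2\gamma^2-ju\ge1-u$. The following facts are proved in the appendix.

\begin{lemma}\label{param}
\begin{itemize}
\item[(i)] $j\ge1$, $f(j)=2(1-u)$, $(1-u)^{-j}\le2$, and $f$ is concave on $\{0,\dots,j\}$.
\item[(ii)] $1.693-1.55u\le2\gamma^2\le1+\ln2-(1+\frac12\ln2)u$. In particular $1.8\le\rho_m<1.9201$, $\rho_m\le1.91$ for $m\le69$, and $\rho_m\le1.9062$ for $m\le50$.
\item[(iii)] $u(m-2j-\frac12)\ge\frac12$ and $u(m-j-1)\ge1$. In particular $m\ge2j+2$.
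\end{itemize}
\end{lemma}

The algorithm places a job of size $p$ on the machine of rank $j+2$ if
\[
\text{(A1)}\ \ \ell_{j+2}+p\le c\Big(V+\frac pm\Big),\qquad
\text{(A2)}\ \ Sp\le\ell_{j+2},\qquad
\text{(A3)}\ \ \frac{\ell_2+\dots+\ell_{j+1}}j\ge\frac SL\,\ell_{2j+2}.
\]
Otherwise it uses the machine of rank $1$.

\begin{theorem}\label{fixed}
For every $m\ge7$, the makespan of this algorithm never exceeds $\rho_m\Lambda_0$.
\end{theorem}
\begin{proof}
Suppose not. Stop at the first violation, and scale so that $\ell_1=L$ when the last job arrives. We use the words open, closed and cheap as in Section 2. The argument given there shows that $\Lambda_0<2$, that some closing job is cheap, and that before the last job
\begin{equation}\label{vol2}
cV-L<2(1-u).
\end{equation}

Call the schedule \emph{ripe} if the $\min\{n,j\}$ largest loads of open machines have average at least $S$. The schedule is ripe after a job closes the machine of rank $j+2$. Indeed, if $\ell_{2j+2}<L$, the machines of ranks $j+3,\dots,2j+2$ are open, and their loads are at least $\ell_{j+2}\ge S$ by (A2). If $\ell_{2j+2}\ge L$, apply (A3) to the ranks $2,\dots,j+1$.

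Every other placement preserves ripeness. Moreover, the schedule is ripe when a cheap job closes the machine of rank $1$. So it is ripe after any cheap closing job, and it stays ripe.

Consider a closing job that arrives when $n\le j$, and put $T=\ell_{j+2}\ge L$. The job goes to rank $1$. It satisfies (A2), since $p<2$. So it violates (A3), in which case we call it \emph{blocked}, or it violates (A1).

A cheap such job is blocked. Otherwise, all loads would be at least $S$, and $m-j-1\ge1/u$ of them at least $T$. The failure of (A1) would then give $p(1-u)>2\gamma^2-nu\ge1-u$, that is, $p>1$.

If there is a blocked job, choose the moment just after the last one. If there is none, choose the moment at which $n$ drops to $j$. In the first case the schedule was ripe when that job arrived, because any cheap closing job is either blocked or arrives when $n>j$. In the second case it is ripe at the chosen moment.

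Let $F$ be the set of open machines at the chosen moment, and write $|F|=j-i$. Their total load is at least $(j-i)S$, so $X:=cV_F-L$ is at least $2\gamma^2-(j-i)u$. If $i\ge1$, the blocked job saw $\ell_2+\dots+\ell_{j+1}\ge jS+i$. The failure of (A3) and $L/S>2$ then give
\begin{equation}\label{block}
\ell_{2j+2}>L+2i/j .
\end{equation}

Let $\delta$ be the largest value of $T-L$ seen by a later closing job, or $0$ if there is none. When such a job arrives with $n=s$, at least $m-2j-1+s$ machines outside $F$ have load at least $T$. By Lemma~\ref{param}(iii),
\[
1-u(m-2j-1+s)\le\theta_s:=\max\{0,\ \tfrac12-(s-\tfrac12)u\}.
\]
The job violates (A1), so $p>X+up-\theta_s\delta$. It therefore raises $X$ to at least $(X-u\theta_s\delta)/(1-u)$.

By convexity, $u\sum_{s\ge1}\theta_s\le\int_0^{1/2}(\frac12-t)\,dt=\frac18$. Since $(1-u)^{-j}\le2$, the final value of $X$ is at least $f(j-i)-\delta/4$.

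Let $\omega m$ be the final total overshoot at level $L$ outside $F$. Then $c\omega\ge u(m-2j)\delta\ge\delta/2$. By \eqref{block}, also $c\omega\ge u(m-2j-1)\cdot2i/j\ge(1-u)i/j$. Averaging these two bounds, we get at the end
\[
cV-L=X+c\omega\ \ge\ f(j-i)+\frac{1-u}2\cdot\frac ij .
\]
By Lemma~\ref{param}(i) and (ii), $f(j)-f(0)=2(1-u)-2\gamma^2\le(1-u)/2$. By concavity, the right side above is therefore at least $f(j)=2(1-u)$. This contradicts \eqref{vol2}.
\end{proof}

For moderate $m$, nothing more can be extracted from the classical estimates. The instance below uses the phase structure of \cite{FKT89,Albers02,XT26}.

\begin{theorem}\label{tight}
Let $7\le m\le50$. For every deterministic online algorithm, there is an instance on which its makespan is at least $\rho_m\Lambda_0$.
\end{theorem}
\begin{proof}
Present $m$ jobs of size $(1-\gamma)S$, and then $m$ jobs of size $\gamma S$. Two jobs of the first phase on one machine give makespan $2\Lambda_0$. During the second phase $\Lambda_0\le S$, and two of its jobs on one machine give load $cS$. In either case we stop. Otherwise all loads now equal $S$.

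The third phase consists of $m-j$ jobs of size $1$, followed by jobs of sizes $(2\gamma^2-ju)(1-u)^{-s}$ for $s=1,\dots,j$. Each of these sizes $p$ lies in $[1,2)$, so $L+p\ge cp$. Each also satisfies $L+p\ge cV$ once the job is included, with equality for the last $j$ jobs.

During this phase $q_{m+1}=\gamma S$. The inequality $L+1\ge2c\gamma S$ is equivalent to $4\gamma^3+2\gamma^2-4\gamma-1\le0$, which holds for $0.8\le\gamma\le0.9062$. So two jobs of the third phase on one machine give load at least $L+p\ge c\Lambda_0$, and we stop.

Otherwise all loads are at least $L$, and $cV-L=f(j)=2(1-u)$. A final job of size $2$ gives $\Lambda_0=2$ and makespan at least $L+2=2c$.
\end{proof}

We now combine the bounds. Use List Scheduling for $m\le6$, Theorem~\ref{fixed} with Lemma~\ref{param}(ii) for $7\le m\le69$, and Theorem~\ref{large} for $m\ge70$.

\begin{theorem}\label{main}
For every number of identical machines, there is a deterministic polynomial-time online algorithm for makespan minimization with competitive ratio at most $1.91$.
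\end{theorem}

\section{Conclusions}

Together with \cite{XT26}, our results place the optimal deterministic ratio for arbitrary $m$ between $1.887111$ and $1.91$. For each $m\ge7$, the optimal ratio is at most $\min\{\rho_m,1.91\}$.

The exact values remain unknown, and we have no reason to think that $1.91$ is optimal. Our analysis looks back over only two phases, the jobs crossing $L$ and those crossing $y_0$, whereas the best lower bounds use about twenty. A natural next step is to apply the same trade-off between imbalance and packing to a third phase. For $7\le m\le50$, Theorem~\ref{tight} shows that any further improvement must also go beyond the classical estimates.

\section{Appendix}

\subsection{Proof of Lemma \ref{param}}

\begin{proof}
(i) The condition in \eqref{rho} fails at $c=\frac32$ and holds at $c=2$. By continuity, it holds with equality at $c=\rho_m$. We have
\[
f(i)-f(i-1)=u(1-u)^{-i}\big(2\gamma^2-iu-(1-u)\big).
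\]
If $2\gamma^2<1-u$, the maximum would be $f(0)<2(1-u)$. So $j\ge0$, and the maximum is $f(j)=2(1-u)$.

Put $X=2\gamma^2-ju\in[1-u,1)$ and $\lambda=-\ln(1-u)$. Then
\begin{equation}\label{lnX}
\ln X=\ln2-(j+1)\lambda,\qquad\text{and so}\qquad j\lambda\le\ln2<(j+1)\lambda .
\end{equation}
This gives $(1-u)^{-j}\le2$. As $u\le\frac27$, it also gives $j\ge1$. The increments of $f$ are nonincreasing whenever $2\gamma^2\le2-u$, which follows from (ii).

(ii) For $0<u\le\frac27$ we have $u/\lambda\le1-u/2$, $\lambda\le1.178u$ and $1-u/\lambda\le0.529u$.

By concavity of the logarithm, $\ln X\ge-(\lambda/u)(1-X)$. With \eqref{lnX}, this gives $2\gamma^2\le1+(u/\lambda)\ln2-u$, and the upper bound follows.

From $X\ge1+\ln X$ and \eqref{lnX},
\[
2\gamma^2\ge1+\ln2-\lambda-j(\lambda-u)\ge1+\ln2-\lambda-(1-u/\lambda)\ln2\ge1.693-1.55u .
\]
The stated bounds on $\rho_m$ follow by substituting $u=c/m$.

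(iii) By \eqref{lnX}, $ju\le(1-u/2)\ln2$. Let $m\ge14$. Then $u<0.1372$, and so $2(0.8863-0.193u)^2<1.693-1.55u$. By (ii), $c\ge1.8863-0.193u$. Therefore
\[
u(m-2j-\tfrac12)\ge c-2\ln2+(\ln2-\tfrac12)u\ge\tfrac12,\qquad u(m-j-1)\ge c-\ln2-u>1 .
\]
For $m=7,\dots,13$, the bound $c\ge1.8$ gives $j\le(m/1.8-\frac12)\ln2$. Thus $j$ is at most $2,2,3,3,3,4,4$, respectively. In each case $m-2j-\frac12\ge m/3.6$ and $m-j-1\ge m/1.8$, as required.

Finally, $m-2j\ge\frac12+\frac m{2c}>2$.
\end{proof}

\end{document}
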